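\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\pb}{\operatorname{pb}}
\newcommand{\Sim}{\operatorname{Sim}}

\begin{document}

\title[Similarity estimates for polynomially bounded matrices]{Similarity estimates for polynomially bounded matrices via weighted Plancherel inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

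\begin{abstract}
Consider the $n\times n$ matrices that satisfy von Neumann's inequality up to a constant $M>1$, and let $S(n,M)$ be the largest condition number needed to make such a matrix similar to a contraction. For fixed $M$, results of Pisier and Bourgain place $S(n,M)$ between constant multiples of $\sqrt{\log n}$ and $\log n$. We prove that the correct exponent of the logarithm is $1$. First we show that $S(n,M)\le CM^2\log n$. Next we construct nilpotent matrices that attain this bound up to a factor exponential in the number of logarithms needed to bring $n$ below $M$. Hence $\sup_M S(n,M)/M^2$ has exact order $\log n$, and for fixed $M$ the ratio $(\log n)/S(n,M)$ is eventually smaller than every iterated logarithm of $n$. The same estimates hold for semigroup generators with a bounded $H^\infty$-calculus. The proofs use weighted versions of the Plancherel estimates that underlie the $\mathcal B$-calculus.
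\end{abstract}

\maketitle

\section{Introduction}
A common way to prove the stability of a recursion $x_{k+1}=Tx_k$ on a Hilbert space is to find an equivalent Hilbert norm in which $T$ is a contraction. We ask how far this norm must be from the original one when $T$ already has a bounded functional calculus on the unit disc $\D$. The two quantities to be compared are the following.

\begin{definition}
Let $T$ be a bounded operator on a Hilbert space.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item The \emph{polynomial bound} $\pb(T)$ is the supremum of $\|f(T)\|$ over all polynomials $f$ with $|f|\le1$ on $\D$. If it is finite, $T$ is called \emph{polynomially bounded}.
\item The \emph{similarity constant} $\Sim(T)$ is the infimum of $\|R\|\,\|R^{-1}\|$ over all invertible $R$ with $\|RTR^{-1}\|\le1$.
\end{enumerate}
\end{definition}

Von Neumann's inequality gives $\pb(T)\le\Sim(T)$. Halmos \cite{Halmos} asked whether $\pb(T)<\infty$ implies $\Sim(T)<\infty$, and Pisier \cite{Pisier97} showed that it does not; other proofs were given in \cite{DP,Kislyakov}. For matrices the implication is true, and Halmos's problem becomes that of finding the growth of
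\[
S(n,M)\coloneqq\sup\{\Sim(T):T\in\C^{n\times n},\ \pb(T)\le M\}.
\]
Bourgain \cite{Bourgain86} proved that
\begin{equation}\label{eq:Bourgain}
S(n,M)\le CM^4\log n\qquad(n\ge2);
\end{equation}
see also \cite[Chapter~4]{PisierBook}. In the other direction, the finite-dimensional version of the example in \cite{Pisier97} gives, for each $M>1$,
\begin{equation}\label{eq:Pisier}
S(n,M)\ge c_M\sqrt{\log n}\qquad(n\ge2).
\end{equation}
To our knowledge, neither exponent of the logarithm has been improved since. Logarithmic bounds are known to be sharp in a neighbouring problem, where the coefficients of a polynomial are arbitrary operators commuting with a contraction \cite[Chapter~4]{PisierBook}, \cite[Section~2]{Hartz}. Those examples have similarity constant $1$ and give no information on $S(n,M)$.

The purpose of this paper is to decide between the exponents in \eqref{eq:Bourgain} and \eqref{eq:Pisier}. Let $\log^{(k)}$ be the $k$-th iterate of the logarithm, with $\log^{(0)}n=n$, and put
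\[
\kappa(n,M)\coloneqq\min\{k\in\N_0:\log^{(k)}n\le M\},\qquad \log^*n\coloneqq\kappa(n,1).
\]
We prove that there are absolute constants $c,C>0$ such that
\begin{equation}\label{eq:main}
\bigl(c\,(1-M^{-1})^2\bigr)^{\kappa(n,M)}M^2\log n\ \le\ S(n,M)\ \le\ CM^2\log n.
\end{equation}
The lower estimate holds for all $M>1$ and $n\ge(2M)^C$, and the upper one for all $M\ge1$ and $n\ge2$.

For fixed $M>1$, the estimate \eqref{eq:main} gives $S(n,M)\ge c_M^{\log^*n}\log n$ for large $n$. In particular,
\begin{equation}\label{eq:fixedM}
\lim_{n\to\infty}\frac{S(n,M)\log^{(k)}n}{\log n}=\infty\qquad\text{for every }k\in\N .
\end{equation}
Thus Bourgain's exponent is the correct one, even when $M$ is arbitrarily close to $1$. If $M$ grows with $n$ at least like some iterated logarithm, then the two sides of \eqref{eq:main} match. Indeed, for each $k\in\N$,
\begin{equation}\label{eq:sharp}
S(n,M)\asymp M^2\log n\qquad\text{if }M\ge2,\quad M\ge\log^{(k)}n,\quad n\ge(2M)^C,
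\end{equation}
with constants depending only on $k$. Consequently, the best constant $\beta(n)$ in the inequality $\Sim(T)\le\beta(n)\pb(T)^2$ for $n\times n$ matrices has exact order $\log n$, and the exponent $2$ cannot be lowered in a bound that is logarithmic in $n$. For fixed $M$, a gap of size $C_M^{\log^*n}$ remains in \eqref{eq:main}, and we do not close it.

Our method comes from the $\mathcal B$-calculus of Batty, Gomilko, and Tomilov \cite{BGT}, whose discrete ancestor is due to Peller \cite{Peller}. In that calculus one estimates $\langle f(A)x,y\rangle$ by splitting a reproducing kernel between $x$ and $y$, and then applying Plancherel's theorem to each half. Wakaiki \cite[Lemma~2.2 and Proposition~2.3]{Wakaiki} showed that additional information about a semigroup can be fed into this scheme by replacing a Plancherel estimate with a weighted one. Weights also appear in both of our proofs. For the upper estimate, polynomial boundedness supplies weights adapted to $x$ and $y$. For the lower estimate, we prescribe matrix weights on $K$ concentric circles and build an operator around them. The weights are random projections. On any single vector they act almost like the constant weight, so scalar functions see only a bounded Littlewood--Paley sum. A matrix-valued function, however, can follow the projections and collect a fixed amount from every circle.

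Section~\ref{sec:upper} recalls the tools we need and proves the upper estimate. Section~\ref{sec:lower} contains the construction for the lower estimate. Section~\ref{sec:semigroup} transfers both estimates to semigroup generators by the Cayley transform.

\subsection*{Notation}
We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. The unit circle is $\T$, and $\sigma$ is normalized arc length on it. The disc algebra is $\cA$, the Hardy spaces on $\D$ are $H^1$, $H^2$, and $H^\infty$, and $g_\rho(z)\coloneqq g(\rho z)$. The Poisson kernel at $a\in\D$ is $\Pi_a(z)\coloneqq(1-|a|^2)/|z-a|^2$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

If $T$ is polynomially bounded on a Hilbert space $\cH$, then $f(T)$ is defined for $f\in\cA$ by continuity. An operator $R$ on $\cH$ acts on $x=(x_1,\dots,x_d)\in\cH^d$ by $Rx\coloneqq(Rx_1,\dots,Rx_d)$. For a $d\times d$ matrix function $F=(F_{\nu\mu})$ with entries in $\cA$, we set
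\[
\|F\|_\infty\coloneqq\sup_{z\in\D}\|F(z)\|,\qquad F(T)x\coloneqq\Bigl(\sum_\mu F_{\nu\mu}(T)x_\mu\Bigr)_{\nu}.
\]

\section{Upper estimate}\label{sec:upper}
We begin with the unweighted argument and the three published theorems on which this section relies. We then insert weights into the argument.

\subsection{Background and basic facts}
Paulsen's theorem \cite[Chapter~9]{Paulsen} states that
\begin{equation}\label{eq:Paulsen}
\Sim(T)=\sup\{\|F(T)\|:F\text{ is a matrix polynomial},\ \|F\|_\infty\le1\},
\end{equation}
where square matrices of every order are allowed.

The $\mathcal B$-calculus argument bounds $\|F(T)\|$ in terms of the degree $N\ge1$ of $F$; see \cite{Peller} and \cite[Section~2]{Hartz}. Let $g$ be the Taylor polynomial of $(1-z)^{-1/2}$ of degree $N$. The first $N+1$ coefficients of $g^2$ equal $1$, and therefore
\[
\langle F(T)x,y\rangle=\int_\T\bigl\langle (F(\zeta)\otimes I)g(\bar\zeta T)x,\,g(\bar\zeta T)^*y\bigr\rangle\,d\sigma(\zeta).
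\]
Applying the Cauchy--Schwarz inequality and Plancherel's theorem on both sides, we get
\begin{equation}\label{eq:Peller}
\|F(T)\|\le\sup_{l\ge0}\|T^l\|^2\,\|g\|_2^2\,\|F\|_\infty\le C\pb(T)^2\log(N+1)\,\|F\|_\infty .
\end{equation}

The weights will come from Bourgain's theorem that operators from $\cA$ to a Hilbert space are $2$-summing \cite{Bourgain84}; see also \cite[Chapter~III.I]{Wojtaszczyk}. Its use in the similarity problem goes back to \cite{Bourgain86}. Together with Pietsch's domination theorem, it takes the following form.

\begin{theorem}\label{thm:GT}
For every bounded linear map $u$ from $\cA$ to a Hilbert space, there is a probability measure $\mu$ on $\T$ such that $\|u(f)\|\le C\|u\|\,\|f\|_{L^2(\mu)}$ for all $f\in\cA$.
\end{theorem}

We also need Bonsall's theorem \cite{Bonsall} that Hankel forms can be tested on the normalized kernels $k_a(z)\coloneqq(1-|a|^2)^{1/2}/(1-\bar az)$.

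\begin{theorem}\label{thm:Bonsall}
Every bounded linear functional $\Lambda$ on $H^1$ satisfies
\[
\sup_{\|g\|_2,\,\|h\|_2\le1}|\Lambda(gh)|\le C\sup_{a\in\D}\ \sup_{\|h\|_2\le1}|\Lambda(k_ah)|,
\]
where $g$ and $h$ range over $H^2$.
\end{theorem}

\subsection{Operator norm estimate for polynomially bounded matrices}
The next theorem replaces the degree in \eqref{eq:Peller} by the dimension and keeps the exponent $2$.

\begin{theorem}\label{thm:upper}
If $n\ge2$ and $T\in\C^{n\times n}$ is polynomially bounded, then
\[
\Sim(T)\le C\pb(T)^2\log n.
\]
\end{theorem}

The logarithm comes from the reproducing kernel of a model space.

\begin{lemma}\label{lem:kernel}
Let $b$ be a Blaschke product of degree $n\ge2$. For $\zeta\in\T$, define
\[
h_\zeta(z)\coloneqq\frac{1-\overline{b(\zeta)}b(z)}{1-\bar\zeta z},\qquad L(z)\coloneqq\int_\T|h_\zeta(z)|\,d\sigma(\zeta).
\]
Then $\|L\|_{L^2(\T)}\le C\log n$.
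\end{lemma}

\begin{proof}
The function $h_\zeta(z)$ is the kernel of the orthogonal projection onto the $n$-dimensional space $H^2\ominus bH^2$. Hence $U(z)\coloneqq\int_\T|h_\zeta(z)|^2d\sigma(\zeta)$ has integral $n$ over $\T$. Fix $z\in\T$. On the arc $|\zeta-z|\le1/(1+U(z))$ we use the Cauchy--Schwarz inequality, and off this arc we use $|h_\zeta(z)|\le2/|\zeta-z|$. This gives $L(z)\le C\log(e+U(z))$. Since $t\mapsto\log^2(e+t)$ is concave on $[0,\infty)$, Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $M\coloneqq\pb(T)$ and $\cH\coloneqq\C^n$. Fix a $d\times d$ matrix polynomial $F$ with $\|F\|_\infty\le1$, unit vectors $x,y\in\cH^d$, and $\rho\in(0,1)$. By \eqref{eq:Paulsen}, it is enough to bound $|\langle F(\rho T)x,y\rangle|$ by $CM^2\log n$.

Step~1: We derive two weighted estimates. Apply Theorem~\ref{thm:GT} to the map $f\mapsto f(T)x$, and let $\mu$ be the resulting measure. The function $\int\Pi_{\rho\zeta}\,d\mu(\zeta)$ is continuous and strictly positive on $\T$, with integral $1$. It therefore equals $|o_1|^2$ for an outer function $o_1$ with $o_1,1/o_1\in H^\infty$ and $\|o_1\|_2=1$. By subharmonicity,
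\[
\|f(\rho T)x\|\le CM\|f_\rho\|_{L^2(\mu)}\le CM\|fo_1\|_2\qquad(f\in H^2).
\]
The same argument applies to $f\mapsto f(T)^*y$, which is linear as a map into the conjugate Hilbert space. It gives a function $o_2$ of the same kind with $\|f(\rho T)^*y\|\le CM\|fo_2\|_2$.

For an operator $R$ on $\cH^d$ that commutes with $T$, define
\[
\Lambda_R(u)\coloneqq\Bigl\langle R\,\Bigl(\frac{u}{o_1o_2}\Bigr)(\rho T)x,\,y\Bigr\rangle\qquad(u\in H^1).
\]
Factor $u=gh$ with $g,h\in H^2$ and $\|g\|_2\|h\|_2=\|u\|_1$. Then
\[
\Lambda_R(u)=\bigl\langle R\,(g/o_1)(\rho T)x,\ (h/o_2)(\rho T)^*y\bigr\rangle,
\]
and hence
\begin{equation}\label{eq:LambdaR}
|\Lambda_R(u)|\le CM^2\|R\|\,\|u\|_1 .
\end{equation}
Set $\Lambda\coloneqq\Lambda_{F(\rho T)}$. Since $\langle F(\rho T)x,y\rangle=\Lambda(o_1o_2)$, Theorem~\ref{thm:Bonsall} reduces our task to estimating $\Lambda(k_ah)$ for $a\in\D$ and $\|h\|_2\le1$.

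Step~2: Fix $a$ and $h$, and let $\varphi(z)\coloneqq(a-z)/(1-\bar az)$, so that $\varphi\circ\varphi$ is the identity. Let $b$ be a Blaschke product of degree $n$ whose zeros are the eigenvalues of $\varphi(\rho T)$, counted with multiplicity. Then $b(\varphi(\rho T))=0$. By Cauchy's formula, the function
\[
z\mapsto F(\varphi(z))-\int_\T F(\varphi(\zeta))h_\zeta(z)\,d\sigma(\zeta)
\]
is a holomorphic multiple of $b$. Substituting $z=\varphi(\rho T)$, we obtain
\[
\Lambda(u)=\int_\T\Lambda_{F(\varphi(\zeta))\otimes I}\bigl(u\cdot(h_\zeta\circ\varphi)\bigr)\,d\sigma(\zeta).
\]
Now \eqref{eq:LambdaR} and the identity $|k_a|^2=|\varphi'|$ yield
\[
|\Lambda(k_ah)|\le CM^2\int_\T|k_ah|\,(L\circ\varphi)\,d\sigma\le CM^2\|L\|_{L^2(\T)}.
\]
By Lemma~\ref{lem:kernel}, the right-hand side is at most $CM^2\log n$.
\end{proof}

\section{Lower estimate}\label{sec:lower}
This section proves the left-hand inequality in \eqref{eq:main}, in the following form.

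\begin{theorem}\label{thm:lower}
There are absolute constants $c,C>0$ with the following property. For all $M>1$ and all integers $n\ge(2M)^C$, there exist a nilpotent matrix $T\in\C^{n\times n}$ with $\pb(T)\le M$ and a matrix polynomial $F$ of degree at most $n$ with $\|F\|_\infty\le1$ such that
\[
\Sim(T)\ge\|F(T)\|\ge\bigl(c\,(1-M^{-1})^2\bigr)^{\kappa(n,M)}M^2\log n .
\]
\end{theorem}

We first define a class of examples, then show how to amplify an example, and finally iterate the amplification. The spaces may be infinite-dimensional until the last step. Triangular operators with contractive diagonal have been the source of counterexamples since Foguel's work \cite{Foguel}, and martingale estimates along concentric circles are taken from \cite{Pisier97}.

\subsection{Triangular systems}
\begin{definition}\label{def:system}
Let $s\in\N_0$ and $M_0,N\ge1$. Let $\cH=\bigoplus_{i=-s}^s\cH_i$ be an orthogonal sum with projections $P_i$. A \emph{system of depth $s$, core bound $M_0$, and size $N$} is a quadruple $(T,x,y,F)$ consisting of an operator $T$ on $\cH$, vectors $x\in\cH_{-s}^d$ and $y\in\cH_s^d$, and a $d\times d$ matrix polynomial $F$, with the following properties.
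\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item For every polynomial $f$ with $\|f\|_\infty\le1$, we have $P_if(T)P_j=0$ if $i<j$, $\|P_0f(T)P_0\|\le M_0$, and $\|P_if(T)P_j\|\le1$ if $(i,j)\ne(0,0)$.
\item $\|P_iT^lx\|\le1$ and $\|P_i(T^*)^ly\|\le1$ for all $i$ and all $l\in\N_0$.
\item $\|F\|_\infty\le1$, $d\le N$, and $\deg F\le N$.
\end{enumerate}
The \emph{value} of the system is $|\langle F(T)x,y\rangle|$. Its \emph{corner norm} is the supremum of $\|P_sf(T)P_{-s}\|$ over the polynomials $f$ with $\|f\|_\infty\le1$.
\end{definition}

By (b), $\|x\|,\|y\|\le1$. Our starting system is built from the weights in the classical Schur test for the Hilbert matrix.

\begin{example}\label{ex:base}
Let $L\in\N$. For $0\le j<L$, let $J_j$ be the nilpotent shift $e_l\mapsto e_{l+1}$ on $\C^{j+1}=\operatorname{span}\{e_0,\dots,e_j\}$. Define
\[
S_je_l\coloneqq\Bigl(\frac{l+1}{j-l+1}\Bigr)^{1/4}e_l,\qquad x_j\coloneqq\frac{S_je_0}{3\sqrt{j+1}},\qquad y_j\coloneqq\frac{S_j^{-1}e_j}{3\sqrt{j+1}} .
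\]
Put $T\coloneqq\bigoplus_jS_jJ_jS_j^{-1}$, $x\coloneqq(x_j)_j$, $y\coloneqq(y_j)_j$, and $F(z)\coloneqq\operatorname{diag}(1,z,\dots,z^{L-1})$. Then $\pb(T)\le\max_j\|S_j\|\,\|S_j^{-1}\|=\sqrt L$. Moreover,
\[
\|T^lx\|^2=\|(T^*)^ly\|^2=\frac19\sum_{l\le j<L}\frac{\sqrt{l+1}}{(j+1)\sqrt{j-l+1}}\le\frac29\int_0^\infty\frac{\sqrt{l+1}\,dt}{(t+l+1)\sqrt t}=\frac{2\pi}9<1 .
\]
So $(T,x,y,F)$ is a system of depth $0$, core bound $\sqrt L$, and size $L$. Its value is $\frac19\sum_{j=1}^L1/j$.
\end{example}

We shall twice make an operator nilpotent by tensoring it with a shift. Given $N\in\N$, let $J$ be the nilpotent shift on $\C^{2N}$, and consider the unit vectors
\[
v\coloneqq N^{-1/2}(e_0+\dots+e_{N-1}),\qquad v'\coloneqq(2N)^{-1/2}(e_0+\dots+e_{2N-1}).
\]
The operator $J^l$ is the compression of multiplication by $\lambda^l$ on $L^2(\T)$ to the polynomials of degree less than $2N$. Also $\langle J^lv,v'\rangle=2^{-1/2}$ for $0\le l\le N$. Hence, for projections $P$ and $Q$, polynomials $f$, and matrix polynomials $F$ of degree at most $N$,
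\begin{gather}
\|(P\otimes I)f(T\otimes J)(Q\otimes I)\|\le\sup_{\lambda\in\T}\|Pf(\lambda T)Q\|,\label{eq:J1}\\
\langle F(T\otimes J)(x\otimes v),y\otimes v'\rangle=2^{-1/2}\langle F(T)x,y\rangle.\label{eq:J2}
\end{gather}

The next lemma converts the orbit bounds (b) into Plancherel estimates.

\begin{lemma}\label{lem:normal}
Suppose there is a system of depth $s$, core bound $M_0$, size $D\in\N$, and value $\psi$. Put $q\coloneqq2D$ and $\rho\coloneqq1-1/q$. Then there are an operator $T$ satisfying Definition~\ref{def:system}(a) with the same $s$ and $M_0$, an integer $d\le2D^2$, vectors $x\in\cH_{-s}^d$ and $y\in\cH_s^d$ of norm at most $1$, and a $d\times d$ matrix polynomial $F$ of degree at most $D+2$ such that
\begin{gather}
\|P_ig(T)x\|\le3\|g_\rho\|_2,\qquad\|P_ig(T)^*y\|\le3\|g_\rho\|_2\qquad(g\in\cA,\ |i|\le s),\label{eq:Planch}\\
\|F(z)\|\le\tfrac14|1+z|^2\quad(|z|\le1),\qquad|\langle F(T)x,y\rangle|\ge\psi/6.\label{eq:cutoff}
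\end{gather}
\end{lemma}

\begin{proof}
Let $(T^0,x^0,y^0,F^0)$ be the given system, and take $J,v,v'$ as above with $N=D$. In the following sums, $\omega$ runs over the $q$-th roots of unity. Set
\[
T^1\coloneqq\bigoplus_\omega\omega T^0\otimes J,\qquad F^1(z)\coloneqq\bigoplus_\omega F^0(\bar\omega z).
\]
Let $x_{\mu,\omega}$ and $y_{\mu,\omega}$ be the vectors $q^{-1/2}x^0_\mu\otimes v$ and $q^{-1/2}y^0_\mu\otimes v'$, placed in the summand with index $\omega$. By \eqref{eq:J1}, $T^1$ satisfies (a). By \eqref{eq:J2}, $|\langle F^1(T^1)x,y\rangle|=\psi/\sqrt2$.

Write $g(z)=\sum_l\hat g(l)z^l$. Since $J^q=0$, the discrete Plancherel theorem gives
\[
\|P_ig(T^1)x\|^2=\sum_{l<q}|\hat g(l)|^2\,\|P_i(T^0)^lx^0\|^2\,\|J^lv\|^2\le\rho^{-2(q-1)}\|g_\rho\|_2^2\le e^2\|g_\rho\|_2^2 .
\]
The estimate for $y$ is obtained in the same way.

The mean of $\frac14(1+\lambda z)^2F^1(z)$ over $\lambda\in\T$ is $\frac14F^1(z)$. We can therefore choose $\lambda\in\T$ so that $T\coloneqq\lambda T^1$ and $F(z)\coloneqq\frac14(1+z)^2F^1(\bar\lambda z)$ satisfy $|\langle F(T)x,y\rangle|\ge\psi/(4\sqrt2)$. The rotation by $\lambda$ preserves (a) and \eqref{eq:Planch}.
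\end{proof}

\subsection{Amplification}
The following proposition is the main step. It multiplies both the value of a system and the logarithm of its size by about $K$, and it leaves the core bound unchanged.

\begin{proposition}\label{prop:amp}
There are absolute constants $c_0>0$ and $D_0$ with the following property. Let $D\ge D_0$ and $1\le K\le D$ be integers. Suppose there is a system of depth $s$, core bound $M_0$, size $D$, and value $\psi\ge1/9$. Then there is a system of depth $s+1$, core bound $M_0$, and size $D^{1600K}$ whose value is at least $c_0K\psi$ and whose corner norm is at most $1/D$.
\end{proposition}

Throughout this subsection, $D$ is larger than a suitable absolute constant, and
\[
q\coloneqq2D,\quad\rho\coloneqq1-1/q,\quad r\coloneqq D^{10},\quad m\coloneqq D^{42},\quad B\coloneqq D^{190},\quad\ell\coloneqq qB .
\]
The exponents are not optimized. We also put
\[
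n_k\coloneqq B\ell^{k-1},\quad t_k\coloneqq1-\frac1{n_k}\quad(1\le k\le K),\qquad R_k\coloneqq1-\frac1{2\ell^k}\quad(0\le k\le K).
\]
Let $\cJ\coloneqq\{(k,j)\in\N\times\N_0:k\le K,\ j<n_k\}$, and note that
\begin{equation}\label{eq:count}
\#\cJ\le2n_K\le\ell^K\le D^{192K}.
\end{equation}
To each $p=(k,j)\in\cJ$ we attach a point of $\T$ and an automorphism of $\D$:
\[
\omega_p\coloneqq e^{2\pi\mathrm ij/n_k},\qquad\varphi_p(z)\coloneqq\omega_p\frac{z+t_k}{1+t_kz}.
\]
For $\zeta=e^{2\pi\mathrm i\theta}$ with $0\le\theta<1$, let
\[
\cJ_k(\zeta)\coloneqq\{(k,j)\in\cJ:\lfloor j/B\rfloor=\lfloor\ell^{k-1}\theta\rfloor\}.
\]
We call these sets \emph{groups}. Each group has $B$ elements, and $|\omega_p-\zeta|\le2\pi\ell^{1-k}$ for $p\in\cJ_k(\zeta)$. Let $\Omega$ be the set of pairs $(p,\zeta)$ with $p\in\cJ_k(\zeta)$ for some $k$. We give it the measure of total mass $K$ defined by
\[
\int_\Omega h\coloneqq\sum_{k=1}^K\int_\T\frac1B\sum_{p\in\cJ_k(\zeta)}h(p,\zeta)\,d\sigma(\zeta).
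\]
For such a pair we write $w\coloneqq R_{k-1}\zeta$. The point $w$ depends on $k$ and $\zeta$, but not on the choice of $p$ within the group.

Two lemmas are needed. The first contains the estimates for scalar weights.

\begin{lemma}\label{lem:geom}
There are absolute constants $C_1$ and $C_2$ such that the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item For $f\in\cA$ and $a\in H^2(\C^m)$,
\[
\int_\Omega\bigl\|(f\circ\varphi_p)_\rho-f(w)\bigr\|_2^2\,\|a(w)\|^2\le C_1\|f\|_\infty^2\|a\|_2^2 .
\]
\item For $z\in\T$ and $(p,\zeta)\in\Omega$,
\[
\sum_{p'\in\cJ}\tfrac14|1+\varphi_{p'}^{-1}(z)|^2\le C_2K,\qquad\tfrac14|1+\varphi_p^{-1}(w)|^2\le4B^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use two elementary estimates, valid with absolute constants for $z\in\T$ and $0<|u|<1$:
\begin{equation}\label{eq:elem}
|z-u|^2\asymp(1-|u|)^2+\Bigl|z-\frac u{|u|}\Bigr|^2,\qquad\sum_{0\le j<n_k}\frac1{1+n_k^2|z-\omega_{(k,j)}|^2}\le C .
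\end{equation}

Step~1: Fix $k$ and $\zeta$. Put $u\coloneqq R_{k-1}\zeta/R_k$ and $u_p\coloneqq t_k\omega_p/R_k$. We claim that
\begin{equation}\label{eq:Poisson}
\frac1B\sum_{p\in\cJ_k(\zeta)}\Pi_{u_p}(z)\le C\,\Pi_u(z)\qquad(z\in\T).
\end{equation}
With $\tau\coloneqq\ell^{1-k}=B/n_k$, we have
\[
\tau/4\le1-|u|\le\tau,\qquad1/(2n_k)\le1-|u_p|\le2/n_k .
\]
If $|z-\zeta|\le4\pi\tau$, then \eqref{eq:elem} shows that $\Pi_u(z)\ge c/\tau$ and that the left-hand side of \eqref{eq:Poisson} is at most $Cn_k/B=C/\tau$. Otherwise $|z-\omega_p|\ge|z-\zeta|/2$ for every $p$ in the group, so $\Pi_{u_p}(z)\le C\tau/|z-\zeta|^2\le C\Pi_u(z)$. This proves the claim.

Step~2: We show that, for $g\in H^2(\C^m)$,
\begin{equation}\label{eq:square}
\int_\Omega\int_\T\|g(\varphi_p(\rho z))-g(w)\|^2\,d\sigma(z)\le C\|g\|_2^2 .
\end{equation}
For $|z|\le1$,
\[
|\varphi_p(\rho z)|\le1-\frac{(1-t_k)(1-\rho)}{1+t_k\rho}<R_k .
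\]
Hence $z\mapsto\varphi_p(\rho z)/R_k$ maps $\overline\D$ into $\D$ and sends $0$ to $u_p$. The function $h(z)\coloneqq\|g(R_kz)-g(w)\|^2$ is subharmonic. Majorizing it by its Poisson integral, we see that the inner integral in \eqref{eq:square} is at most $\int_\T h\,\Pi_{u_p}\,d\sigma$. By \eqref{eq:Poisson}, its average over the group is at most
\[
C\int_\T h\,\Pi_u\,d\sigma=C\Bigl(\int_\T\|g(R_kz)\|^2\,\Pi_u(z)\,d\sigma(z)-\|g(R_{k-1}\zeta)\|^2\Bigr).
\]
Here we used $g(w)=\int_\T g_{R_k}\Pi_u\,d\sigma$. Integration in $\zeta$ gives $C(\|g_{R_k}\|_2^2-\|g_{R_{k-1}}\|_2^2)$, and the sum over $k$ telescopes. This proves \eqref{eq:square}.

Statement (i) follows by applying \eqref{eq:square} to $fa$ and to $a$, because
\[
(f(z')-f(w))a(w)=\bigl[(fa)(z')-(fa)(w)\bigr]-f(z')\bigl[a(z')-a(w)\bigr]\qquad(z'\in\D).
\]

Step~3: For $p=(k,j)$ and $|z|\le1$,
\[
\tfrac12|1+\varphi_p^{-1}(z)|=\frac{(1-t_k)|1+\bar\omega_pz|}{2|1-t_k\bar\omega_pz|}\le\frac1{n_k|1-t_k\bar\omega_pz|}.
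\]
The first estimate in (ii) now follows from \eqref{eq:elem}. The second follows from $|1-t_k\bar\omega_pw|\ge1-R_{k-1}=B/(2n_k)$.
\end{proof}

The second lemma supplies the matrix weights. They are random sign matrices of Johnson--Lindenstrauss type \cite{JL,Achlioptas}. Their rows are almost orthogonal, and yet most members of a group almost preserve the norm of any given vector.

\begin{lemma}\label{lem:signs}
Let $d\le2D^2$. There are unit vectors $v_{p,\mu,\alpha}\in\mathbb R^m$, indexed by $p\in\cJ$, $1\le\mu\le2d$, and $1\le\alpha\le r$, with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item The inner product of two vectors with different indices has modulus at most $D^{-20}$.
\item Define $G_{p,\mu}\colon\C^m\to\C^r$ by $G_{p,\mu}\xi\coloneqq\sqrt{m/r}\,(\langle\xi,v_{p,\mu,\alpha}\rangle)_{\alpha=1}^r$, and put
\[
\Theta_p(\xi,\xi')\coloneqq\Bigl(\sum_{\mu,\nu=1}^{2d}\bigl|\langle G_{p,\mu}\xi,G_{p,\nu}\xi'\rangle-\delta_{\mu\nu}\langle\xi,\xi'\rangle\bigr|^2\Bigr)^{1/2}.
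\]
For all $\xi,\xi'\in\C^m$, the average of $\Theta_p(\xi,\xi')$ over any group is at most $D^{-2}\|\xi\|\,\|\xi'\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all coordinates of all the vectors independently, equal to $\pm m^{-1/2}$ with probability $1/2$ each. Recall Hoeffding's inequality: an average of $N$ independent random variables with values in $[-1,1]$ differs from its mean by more than $t$ with probability at most $2e^{-Nt^2/2}$. Thus each inequality in (i) fails with probability at most $2e^{-D^2/2}$.

For (ii), fix $\mu$ and $\nu$, and let $Z_p\coloneqq G_{p,\nu}^*G_{p,\mu}-\delta_{\mu\nu}I$. The entries of $Z_p$ lie in $[-1,1]$. If $\mu\ne\nu$, they are uncorrelated, with mean $0$ and variance $1/r$. If $\mu=\nu$, then $Z_p$ is symmetric with zero diagonal, and the same holds for the entries above the diagonal. In both cases,
\[
\mathbb E\,|\langle Z_p\xi,\xi'\rangle|^2\le\frac2r\|\xi\|^2\|\xi'\|^2 .
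\]
Fix a group and two entries of $Z_p$. The average of their product over the group differs from its mean by more than $1/(rm^2)=D^{-94}$ with probability at most $2e^{-D^2/2}$.

By \eqref{eq:count} and $K\le D$, we have listed at most $D^{400D}$ bad events in total. For large $D$, some choice of signs avoids all of them. For this choice, expand $|\langle Z_p\xi,\xi'\rangle|^2$ in coordinates. Its average over any group is at most
\[
\frac2r\|\xi\|^2\|\xi'\|^2+\frac1{rm^2}\|\xi\|_{\ell^1}^2\|\xi'\|_{\ell^1}^2\le\frac3r\|\xi\|^2\|\xi'\|^2 .
\]
Summing over $\mu$ and $\nu$ and using the Cauchy--Schwarz inequality gives (ii), since $(12d^2/r)^{1/2}\le D^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
Take $T,x,y,F$, and $d$ from Lemma~\ref{lem:normal}, and take the vectors $v_{p,\mu,\alpha}$ from Lemma~\ref{lem:signs}.

Step~1: We define the new operator. Let
\[
\widehat\cH_{-s-1}\coloneqq H^2(\C^m),\qquad\widehat\cH_i\coloneqq L^2(\Omega;\C^r\otimes\cH_i)\quad(|i|\le s),
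\]
and let $\widehat\cH_{s+1}$ be the space of complex conjugates of functions in $H^2(\C^m)$. Denote the projections of the orthogonal sum of these spaces by $\widehat P_i$, and put $\mathcal K\coloneqq L^2(\Omega;\C^r\otimes\cH)$.

For $f\in\cA$, let $\mathsf M_f$ be multiplication by $f$ on $\widehat\cH_{-s-1}$, and let $\mathsf M_{\bar f}$ be multiplication by $\bar f$ on $\widehat\cH_{s+1}$. On $\mathcal K$, let $\pi(f)$ and $\pi_0(f)$ be multiplication by $I\otimes(f\circ\varphi_p)(T)$ and by $f(w)$, respectively. Set $\Delta(f)\coloneqq\pi(f)-\pi_0(f)$. Define bounded operators $V\colon\widehat\cH_{-s-1}\to\mathcal K$ and $W\colon\widehat\cH_{s+1}\to\mathcal K$ by
\[
(Va)(p,\zeta)\coloneqq\sum_{\mu=1}^dG_{p,\mu}a(w)\otimes x_\mu,\qquad(Wb)(p,\zeta)\coloneqq\sum_{\nu=1}^dG_{p,d+\nu}b(w)\otimes y_\nu .
\]
With the absolute constant $\delta\coloneqq1/(3\sqrt{C_1+4})\le1/6$, put
\[
u(f)\coloneqq\begin{pmatrix}\mathsf M_f&0&0\\\delta\,\Delta(f)V&\pi(f)&0\\\delta^2\,W^*\Delta(f)V&\delta\,W^*\Delta(f)&\mathsf M_{\bar f}^*\end{pmatrix}
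\]
on $\widehat\cH_{-s-1}\oplus\mathcal K\oplus\widehat\cH_{s+1}$. We have $V\mathsf M_f=\pi_0(f)V$ and $\mathsf M_{\bar f}^*W^*=W^*\pi_0(f)$. Furthermore,
\begin{align*}
\Delta(fg)&=\Delta(f)\pi_0(g)+\pi(f)\Delta(g)=\Delta(f)\pi(g)+\pi_0(f)\Delta(g)\\
&=\Delta(f)\pi_0(g)+\Delta(f)\Delta(g)+\pi_0(f)\Delta(g).
\end{align*}
These identities show that $u$ is a bounded unital homomorphism on $\cA$. Hence $u(f)=f(\widehat T)$, where $\widehat T\coloneqq u(z)$.

Step~2: We check Definition~\ref{def:system}(a) and the bound on the corner norm. Let $\|f\|_\infty\le1$. The operators $\mathsf M_f$ and $\mathsf M_{\bar f}^*$ are contractions. The blocks of $\pi(f)$ satisfy (a), because $\|f\circ\varphi_p\|_\infty\le1$. It remains to treat the three entries that contain $\Delta(f)$.

At a point $(p,\zeta)\in\Omega$, write $g\coloneqq f\circ\varphi_p-f(w)$, so that $\|g_\rho\|_2\le2$. Fix $|i|\le s$ and $a\in H^2(\C^m)$, and put $\xi\coloneqq a(w)$. By the Cauchy--Schwarz inequality in $(\mu,\nu)$,
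\begin{align*}
\|(\widehat P_i\Delta(f)Va)(p,\zeta)\|^2&=\sum_{\mu,\nu=1}^d\langle G_{p,\mu}\xi,G_{p,\nu}\xi\rangle\,\langle P_ig(T)x_\mu,P_ig(T)x_\nu\rangle\\
&\le\bigl(\|\xi\|^2+\Theta_p(\xi,\xi)\bigr)\|P_ig(T)x\|^2 .
\end{align*}
By \eqref{eq:Planch}, this is at most $9\|g_\rho\|_2^2\|a(w)\|^2+36\,\Theta_p(a(w),a(w))$.

Since $w$ is constant on each group when $k$ and $\zeta$ are fixed, Lemma~\ref{lem:signs}(ii) gives
\begin{equation}\label{eq:Theta}
\int_\Omega\Theta_p(a(w),b(w))\le KD^{-2}\|a\|_2\|b\|_2\le D^{-1}\|a\|_2\|b\|_2
\end{equation}
whenever $a$ and $b$ belong to $\widehat\cH_{-s-1}$ or $\widehat\cH_{s+1}$. Together with Lemma~\ref{lem:geom}(i), this yields
\[
\|\widehat P_i\Delta(f)V\|^2\le9(C_1+4)=\delta^{-2}.
\]
The same computation gives $\|\widehat P_i\Delta(f)^*W\|\le\delta^{-1}$. There one uses the second estimate in \eqref{eq:Planch} and applies Lemma~\ref{lem:geom}(i) to $\bar b$.

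For the corner, note that the indices $\mu$ and $d+\nu$ never coincide and that $P_sy=y$. Therefore
\begin{align*}
|\langle\Delta(f)Va,Wb\rangle|&\le\int_\Omega\Bigl|\sum_{\mu,\nu=1}^d\langle G_{p,\mu}a(w),G_{p,d+\nu}b(w)\rangle\,\langle g(T)x_\mu,y_\nu\rangle\Bigr|\\
&\le\int_\Omega\Theta_p(a(w),b(w))\,\|P_sg(T)x\|\,\|y\|\le6D^{-1}\|a\|_2\|b\|_2,
\end{align*}
by \eqref{eq:Planch} and \eqref{eq:Theta}. As $6\delta^2\le1$, the corner norm is at most $1/D$. Thus (a) holds with depth $s+1$ and core bound $M_0$.

Let $e_1,\dots,e_m$ be the standard basis of $\C^m$, regarded as constant functions. Let $\hat x$ and $\hat y$ be the tuple $m^{-1/2}(e_1,\dots,e_m)$, viewed in $\widehat\cH_{-s-1}^m$ and in $\widehat\cH_{s+1}^m$, respectively. These are unit vectors, so (b) follows from (a).

Step~3: We construct a bounded matrix function that follows the weights. Define $X_p,Y_p\colon\C^d\otimes\C^r\to\C^m$ by
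\[
X_p(e_\mu\otimes e_\alpha)\coloneqq v_{p,\mu,\alpha},\qquad Y_p(e_\nu\otimes e_\alpha)\coloneqq v_{p,d+\nu,\alpha}.
\]
By Lemma~\ref{lem:signs}(i), with $\eta\coloneqq2D^{-8}\ge drD^{-20}$,
\begin{equation}\label{eq:orth}
\|X_p^*X_{p'}-\delta_{pp'}I\|\le\eta,\qquad\|Y_p^*Y_{p'}-\delta_{pp'}I\|\le\eta .
\end{equation}
Put
\[
\Phi(z)\coloneqq\sum_{p\in\cJ}Y_p\bigl(F(\varphi_p^{-1}(z))\otimes I\bigr)X_p^* .
\]
Fix $z\in\T$, and let $h_p\coloneqq\|F(\varphi_p^{-1}(z))\|$. By \eqref{eq:cutoff} and Lemma~\ref{lem:geom}(ii), we have $h_p\le1$ and $\sum_ph_p\le C_2K$. Hence
\[
\Bigl\|\sum_ph_pX_pX_p^*\Bigr\|=\Bigl\|\bigl(\sqrt{h_ph_{p'}}\,X_p^*X_{p'}\bigr)_{p,p'}\Bigr\|\le1+\eta\sum_ph_p\le2,
\]
and likewise with $Y_p$ in place of $X_p$. The Cauchy--Schwarz inequality gives
\[
\|\Phi(z)\|\le\Bigl\|\sum_ph_pY_pY_p^*\Bigr\|^{1/2}\Bigl\|\sum_ph_pX_pX_p^*\Bigr\|^{1/2}\le2 .
\]
Thus $\|\Phi\|_\infty\le2$.

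Step~4: We estimate $\langle\Phi(\widehat T)\hat x,\hat y\rangle$ from below. Let $\Phi_p$ be the normalized partial trace of $Y_p^*\Phi X_p$ over $\C^r$. It is the $d\times d$ matrix function with entries
\[
(\Phi_p)_{\nu\mu}=\frac1r\sum_{\alpha=1}^r\langle\Phi v_{p,\mu,\alpha},v_{p,d+\nu,\alpha}\rangle=\frac1m\sum_{\beta,\beta'=1}^m\Phi_{\beta'\beta}\,\langle G_{p,\mu}e_\beta,G_{p,d+\nu}e_{\beta'}\rangle .
\]
The second expression and the definition of $u$ show that
\begin{equation}\label{eq:value}
\begin{aligned}
\langle\Phi(\widehat T)\hat x,\hat y\rangle&=\frac{\delta^2}m\sum_{\beta,\beta'=1}^m\langle\Delta(\Phi_{\beta'\beta})Ve_\beta,We_{\beta'}\rangle\\
&=\delta^2\int_\Omega\bigl\langle\bigl(\Phi_p\circ\varphi_p-\Phi_p(w)\bigr)(T)\,x,\,y\bigr\rangle .
\end{aligned}
\end{equation}
For $z\in\T$, the estimates \eqref{eq:orth} give
\[
\|Y_p^*\Phi(z)X_p-F(\varphi_p^{-1}(z))\otimes I\|\le3\eta\sum_{p'}h_{p'}\le6C_2D^{-7}.
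\]
The normalized partial trace is contractive, so $\|\Phi_p-F\circ\varphi_p^{-1}\|_\infty\le6C_2D^{-7}$. Also $\|F(\varphi_p^{-1}(w))\|\le4B^{-2}$, by \eqref{eq:cutoff} and Lemma~\ref{lem:geom}(ii). Consequently,
\[
\Phi_p\circ\varphi_p-\Phi_p(w)=F+E,\qquad\text{where }\|E\|_\infty\le CD^{-7}.
\]
By \eqref{eq:Planch},
\[
|\langle E(T)x,y\rangle|\le\sum_{\mu,\nu=1}^d\|P_sE_{\nu\mu}(T)x_\mu\|\,\|y_\nu\|\le3d^2\|E\|_\infty\le CD^{-3}.
\]
The integrand in \eqref{eq:value} therefore differs by at most $CD^{-3}$ from the constant $\langle F(T)x,y\rangle$. Since $\Omega$ has mass $K$, we obtain
\begin{equation}\label{eq:gain}
|\langle\Phi(\widehat T)\hat x,\hat y\rangle|\ge\delta^2K\bigl(\psi/6-CD^{-3}\bigr).
\end{equation}

Step~5: We replace $\Phi$ by a polynomial. Bernstein's inequality gives $\|F'\|_\infty\le D+2$. Moreover, $\|(\varphi_p^{-1})'\|_\infty\le2n_K$ and $\|X_p\|\,\|Y_p\|\le2$. By \eqref{eq:count},
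\[
\|\Phi'\|_\infty\le8(D+2)n_K^2\le\ell^{2K}.
\]
Let $\Psi$ be the Fej\'er mean of $\Phi$ of degree $N\coloneqq\ell^{8K}\le D^{1600K}$. Then $\|\Psi\|_\infty\le2$. The integral of $|1-z|^2$ against the Fej\'er kernel is $2/(N+1)$, so
\[
\|\Phi-\Psi\|_\infty\le\|\Phi'\|_\infty\sqrt{2/(N+1)}\le\sqrt2\,\ell^{-2}.
\]
Estimating entry by entry with the corner norm, we get
\[
|\langle(\Phi-\Psi)(\widehat T)\hat x,\hat y\rangle|\le m\|\Phi-\Psi\|_\infty\le D^{-3}.
\]
Recall that $\psi\ge1/9$. For $D$ larger than an absolute constant, \eqref{eq:gain} shows that the system $(\widehat T,\hat x,\hat y,\Psi/2)$ has value at least $\delta^2K\psi/24$. This proves the proposition with $c_0\coloneqq\delta^2/24$.
\end{proof}

\subsection{Iteration}
A single amplification of Example~\ref{ex:base} with $L=1$ and $K=D$ already gives size $N$ and value of order $\log N/\log\log N$. Repeating it pushes the loss to deeper and deeper logarithms.

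\begin{proposition}\label{prop:iter}
There are absolute constants $c_1\in(0,1)$ and $\gamma\ge1$ with the following property. For all real $M>1$ and $N\ge1$, there is a system of some depth $s\le\kappa(N,M)$, core bound $\sqrt M$, and size $N$ whose value is at least
\[
\max\{1/9,\ c_1^{s+1}\log(2N)\}.
\]
If $N>(2M)^\gamma$, it can be chosen with $s\ge1$ and corner norm at most $1/M$.
\end{proposition}

\begin{proof}
We choose $\gamma$ below and set $c_1\coloneqq\min\{1/(18(\gamma+1)),\,c_0/6400\}$. The proof is by induction on $\kappa(N,M)$.

Suppose that $N\le(2M)^\gamma$; this covers the case $\kappa(N,M)=0$. Take Example~\ref{ex:base} with $L\coloneqq\lfloor\min\{N,M\}\rfloor$. Its value is at least $\frac19\max\{1,\log(L+1)\}$, and $\log(2N)\le2(\gamma+1)\log(L+1)$. So the assertion holds with $s=0$.

Now let $N>(2M)^\gamma$, and put
\[
N'\coloneqq\max\{\log N,M\},\qquad D\coloneqq\lceil N'\rceil,\qquad K\coloneqq\Bigl\lfloor\frac{\log N}{1600\log D}\Bigr\rfloor .
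\]
Then $\kappa(N',M)=\kappa(N,M)-1$, $K\le D$, and $D^{1600K}\le N$. We have $N>2^\gamma$ and $\log D\le\max\{\log(2\log N),\gamma^{-1}\log N\}$. Hence, if $\gamma$ is a sufficiently large absolute constant, then $D\ge D_0$ and $K\ge1/c_0>1$. In particular,
\[
K\ge\frac{\log N}{3200\log D}\ge\frac{\log(2N)}{6400\log(2N')}.
\]
The induction hypothesis gives a system of depth $s'\le\kappa(N,M)-1$, size $N'\le D$, and value $\psi\ge\max\{1/9,c_1^{s'+1}\log(2N')\}$. Proposition~\ref{prop:amp} turns it into a system of depth $s'+1$ and size $N$, with corner norm at most $1/D\le1/M$. The new value is at least
\[
c_0K\psi\ge\max\{1/9,\ c_1^{s'+2}\log(2N)\}.\qedhere
\]
\end{proof}

It remains to rescale the blocks and pass to a finite-dimensional subspace.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n\ge(2M)^{2\gamma+5}$ and $N\coloneqq\lfloor\sqrt{n/2}\rfloor$. Then $N>(2M)^\gamma$ and $2N\ge\sqrt n$. Let $(T_0,x,y,F)$ be the system given by Proposition~\ref{prop:iter}. Its depth satisfies $1\le s\le\kappa(n,M)$, and its corner norm is at most $1/M$.

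Put $\varepsilon\coloneqq(1-M^{-1})/4$, and define
\[
\Sigma\coloneqq M^{-1}\varepsilon^{-s}P_{-s}+\sum_{|i|<s}\varepsilon^iP_i+M\varepsilon^sP_s,\qquad T_1\coloneqq\Sigma T_0\Sigma^{-1}.
\]
Let $f$ be a polynomial with $\|f\|_\infty\le1$. The diagonal blocks of $f(T_1)$ have norm at most $\sqrt M$. For $i>j$, we have $\|P_if(T_1)P_j\|\le M\varepsilon^{i-j}$; when $(i,j)=(s,-s)$, this uses the bound on the corner norm. Summing over the subdiagonals, we obtain
\[
\pb(T_1)\le\sqrt M+\frac{M\varepsilon}{1-\varepsilon}\le\frac{M+1}2+\frac{M-1}3\le M .
\]
On the other hand, $x\in\cH_{-s}^d$ and $y\in\cH_s^d$, so
\[
|\langle F(T_1)x,y\rangle|=M^2\varepsilon^{2s}|\langle F(T_0)x,y\rangle|\ge\tfrac12c_1^{s+1}\varepsilon^{2s}M^2\log n .
\]

Take $J,v,v'$ as in \eqref{eq:J1} and \eqref{eq:J2}. The vectors $(T_1\otimes J)^l(x_\mu\otimes v)$, with $0\le l<2N$ and $1\le\mu\le d$, span an invariant subspace of $T_1\otimes J$ of dimension at most $2N^2\le n$. Let $T$ be the restriction to this subspace, with a zero summand added to reach dimension $n$. Then $T$ is nilpotent, and $\pb(T)\le M$ by \eqref{eq:J1}. By \eqref{eq:J2},
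\[
\|F(T)\|\ge2^{-3/2}c_1^{s+1}\varepsilon^{2s}M^2\log n\ge\Bigl(\frac{c_1^2}{48}(1-M^{-1})^2\Bigr)^sM^2\log n .
\]
Since $s\le\kappa(n,M)$, the theorem follows from \eqref{eq:Paulsen}.
\end{proof}

Theorems~\ref{thm:upper} and \ref{thm:lower} together give \eqref{eq:main}. The limit \eqref{eq:fixedM} follows because $\log^*n=o(\log^{(k+1)}n)$ for every $k$. In the range of \eqref{eq:sharp} we have $\kappa(n,M)\le k$, which proves that estimate.

\begin{remark}
The polynomial in Theorem~\ref{thm:lower} has degree at most $n$. The theorem therefore also shows that \eqref{eq:Peller} is sharp, to the same precision, within the class of polynomially bounded operators. The proof of \eqref{eq:Peller} used only the bound on the powers of $T$. Thus, for matrix coefficients, a bounded calculus for all scalar functions does not improve the exponent of the logarithm.
\end{remark}

\begin{remark}
In the example of \cite{Pisier97}, the normalized test function has $K$ dyadic pieces, each of norm about $K^{-1/2}$. This is the source of the square root in \eqref{eq:Pisier}. The function $\Phi$ above has $K$ pieces, each of norm about $1$. It stays bounded because, at each point of $\T$, the pieces act on almost orthogonal subspaces.
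\end{remark}

\begin{remark}
Each amplification loses a constant factor, which accounts for the exponent $\kappa(n,M)$. Our results do not decide whether this loss is necessary, that is, whether $S(n,M)\ge c_M\log n$ holds for a fixed $M$.
\end{remark}

\section{Estimates for semigroup generators}\label{sec:semigroup}
We finish with the continuous-time version of \eqref{eq:main}. Let $A\in\C^{n\times n}$ have its spectrum in the open right half-plane $\C_+$. We say that $A$ has an \emph{$H^\infty$-calculus with bound $M$} if $\|f(A)\|\le M\sup_{\C_+}|f|$ for all $f\in H^\infty(\C_+)$. The semigroup $(e^{-tA})_{t\ge0}$ is contractive in the norm $\langle Qx,x\rangle^{1/2}$, where $Q>0$, exactly when $A^*Q+QA\ge0$. Define
\[
\chi(A)\coloneqq\inf\bigl\{(\|Q\|\,\|Q^{-1}\|)^{1/2}:Q>0,\ A^*Q+QA\ge0\bigr\}.
\]

\begin{theorem}
There are absolute constants $c,C>0$ such that the following hold.
\begin{enumerate}
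\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item If $n\ge2$ and $A\in\C^{n\times n}$ has an $H^\infty$-calculus with bound $M$, then $\chi(A)\le CM^2\log n$.
\item For $M>1$ and $n\ge(2M)^C$, there is a matrix $A\in\C^{n\times n}$ with spectrum $\{1\}$ that has an $H^\infty$-calculus with bound $M$ and satisfies
\[
\chi(A)\ge\bigl(c\,(1-M^{-1})^2\bigr)^{\kappa(n,M)}M^2\log n .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T\coloneqq(A-I)(A+I)^{-1}$, whose spectrum lies in $\D$. The map $z\mapsto(z-1)/(z+1)$ is conformal from $\C_+$ onto $\D$, so $A$ has an $H^\infty$-calculus with bound $M$ if and only if $\pb(T)\le M$. Moreover,
\[
(A+I)^*(Q-T^*QT)(A+I)=2(A^*Q+QA).
\]
Writing $Q=R^*R$, we see that $A^*Q+QA\ge0$ if and only if $\|RTR^{-1}\|\le1$. Hence $\chi(A)=\Sim(T)$, and (i) follows from Theorem~\ref{thm:upper}. For (ii), take $A\coloneqq(I+T)(I-T)^{-1}$, where $T$ is the nilpotent matrix of Theorem~\ref{thm:lower}.
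\end{proof}

\begin{thebibliography}{99}
\bibitem{Achlioptas} D. Achlioptas, \emph{Database-friendly random projections: Johnson--Lindenstrauss with binary coins}, J. Comput. System Sci. \textbf{66} (2003), 671--687.

\bibitem{BGT} C. Batty, A. Gomilko, and Yu. Tomilov, \emph{A Besov algebra calculus for generators of operator semigroups and related norm-estimates}, Math. Ann. \textbf{379} (2021), 23--93.

\bibitem{Bonsall} F. F. Bonsall, \emph{Boundedness of Hankel matrices}, J. London Math. Soc. (2) \textbf{29} (1984), 289--300.

\bibitem{Bourgain84} J. Bourgain, \emph{New Banach space properties of the disc algebra and $H^\infty$}, Acta Math. \textbf{152} (1984), 1--48.

\bibitem{Bourgain86} J. Bourgain, \emph{On the similarity problem for polynomially bounded operators on Hilbert space}, Israel J. Math. \textbf{54} (1986), 227--241.

\bibitem{DP} K. R. Davidson and V. I. Paulsen, \emph{Polynomially bounded operators}, J. Reine Angew. Math. \textbf{487} (1997), 153--170.

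\bibitem{Foguel} S. R. Foguel, \emph{A counterexample to a problem of Sz.-Nagy}, Proc. Amer. Math. Soc. \textbf{15} (1964), 788--790.

\bibitem{Halmos} P. R. Halmos, \emph{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. \textbf{76} (1970), 887--933.

\bibitem{Hartz} M. Hartz, \emph{On von Neumann's inequality on the polydisc}, Math. Ann. \textbf{391} (2025), 5235--5264.

\bibitem{JL} W. B. Johnson and J. Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26} (1984), 189--206.

\bibitem{Kislyakov} S. V. Kislyakov, \emph{Operators (not) similar to a contraction: Pisier's counterexample in terms of singular integrals}, Zap. Nauchn. Sem. POMI \textbf{247} (1997), 79--95.

\bibitem{Paulsen} V. I. Paulsen, \emph{Completely Bounded Maps and Operator Algebras}, Cambridge University Press, 2002.

\bibitem{Peller} V. V. Peller, \emph{Estimates of functions of power bounded operators on Hilbert spaces}, J. Operator Theory \textbf{7} (1982), 341--372.

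\bibitem{Pisier97} G. Pisier, \emph{A polynomially bounded operator on Hilbert space which is not similar to a contraction}, J. Amer. Math. Soc. \textbf{10} (1997), 351--369.

\bibitem{PisierBook} G. Pisier, \emph{Similarity Problems and Completely Bounded Maps}, 2nd ed., Lecture Notes in Math. 1618, Springer, 2001.

\bibitem{Wakaiki} M. Wakaiki, \emph{Decay estimates for Cayley transforms and inverses of semigroup generators via the $\mathcal B$-calculus}, arXiv:2312.05692.

\bibitem{Wojtaszczyk} P. Wojtaszczyk, \emph{Banach Spaces for Analysts}, Cambridge University Press, 1991.
\end{thebibliography}

\end{document}
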